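\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Asymptotics of the Donaldson invariants of symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\cpbar{\overline{\mathbb{CP}^2}}
\newcommand\zz{\mathbb{Z}}
\newcommand\rr{\mathbb{R}}
\newcommand\qq{\mathbb{Q}}
\newcommand\cc{\mathbb{C}}
\newcommand\calt{\mathcal{T}}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\erf{erf}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator*\Res{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We show that the Donaldson invariants of every simply connected symplectic $4$-manifold, including those with $b^+=1$, are nonzero on large powers of the symplectic class, and we find their exact asymptotics up to sign. The same formula holds for all symplectic $4$-manifolds with $b^+>1$. The proof gives a structure theorem and the wall-crossing formula for simply connected manifolds with $b^+=1$.
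\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the values of Donaldson invariants on powers of a symplectic class. Donaldson \cite{D-poly} showed that on a simply connected projective surface these values are eventually nonzero for a hyperplane class. Sivek \cite{Sivek} proved a symplectic counterpart when $b_1=0$ and $b^+>1$: the invariants do not vanish, the canonical class $K_X$ is a basic class, and in the simple type case $\pm K_X$ are the only basic classes which are extremal for an integral symplectic form. This leaves out the manifolds with $b^+=1$, such as exotic rational surfaces, whose invariants depend on a chamber and are not described by finitely many basic classes. We treat these manifolds as well, and we determine the size of the invariants. Write $\chi_h=\frac12(1-b_1+b^+)$.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a closed symplectic $4$-manifold which is simply connected or has $b^+(X)>1$. Let $h\in H_2(X;\rr)$ be dual to $[\omega]$, and let $w\in H^2(X;\zz)$. If $b^+(X)=1$, compute the invariants in any chamber whose closure contains $h$. Then as $n\to\infty$ with $n\equiv -w^2-3\chi_h \pmod 4$,
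\[
D^w_X(h^n)\sim \pm\, 2^{\frac52+K_X^2-\chi_h}\left(\frac{nh^2}{e}\right)^{n/2}\exp\left((K_X\cdot h)\sqrt{\frac{n}{h^2}}-\frac{(K_X\cdot h)^2}{4h^2}\right),
\]
with a sign independent of $n$. Moreover $K_X$ is a basic class, and every other basic class $K$ satisfies $K\cdot h<K_X\cdot h$.
\end{theorem}

No assumption of simple type or of integrality is made. When $b^+>1$ the basic classes come in pairs $\pm K$, so the last statement contains the inequality of \cite[Theorem 1.1]{Sivek}. If also $b_1=0$, the formula is what Witten's conjecture predicts; that conjecture was proved by Feehan and Leness \cite{FL-witten} subject to a gluing hypothesis. The main new case is $b^+=1$. Here the formula appears to be new even for $\mathbb{CP}^2$, where it reads $2^{21/2}(n/e)^{n/2}e^{-3\sqrt n-9/4}$. We do not determine the sign, and we do not reach manifolds with $b^+=1$ and $\pi_1\neq1$.

The meaning of ``basic class'' for $b^+=1$ is supplied by the next theorem, an asymptotic version of the structure theorem of Kronheimer and Mrowka \cite{KM-structure}. In it $x$ is the point class and $D^w_{X,h}$ is the invariant at the period point $h$.

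\begin{theorem}\label{thm:structure}
Let $X$ be a smooth, closed, simply connected $4$-manifold with $b^+(X)=1$, let $\Omega$ be a component of its positive cone, and let $w\in H^2(X;\zz)$. There is a unique formal sum
\begin{equation}\label{eq:T}
\calt^w_X(\Gamma,p)=e^{\Gamma^2/2+2p}\sum_{K\in H^2(X;\rr)} P_K(\Gamma,p)\,e^{K\cdot\Gamma},
\end{equation}
with each $P_K$ a polynomial, which has the following property. For every $h\in\Omega$ and all large $A$, only finitely many $K$ with $K\cdot h>-A$ have $P_K\ne0$, the series $D^w_{X,h}(e^{th+px})$ is entire in $t$, and
\begin{equation}\label{eq:asymp}
D^w_{X,h}(e^{th+px})=e^{t^2h^2/2+2p}\sum_{K\cdot h>-A}P_K(th,p)\,e^{tK\cdot h}+O\big(e^{|t|^2h^2/2-A|t|/2}\big)
\end{equation}
as $t\to\infty$ in the sector $|\arg t|\le\pi/4$.
\end{theorem}

We call $K$ a \emph{basic class} if $P_K\neq0$. The last assertion of Theorem \ref{thm:main} is then the analogue of the constraint found by Taubes \cite{Taubes} for Seiberg--Witten invariants.

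To prove Theorem \ref{thm:structure} we need the wall-crossing terms. Kotschick and Morgan \cite{KoM} conjectured that they are universal, and G{\"o}ttsche \cite{G} deduced a formula for them from this conjecture. The formula was proved for good walls on projective surfaces by G{\"o}ttsche, Nakajima and Yoshioka \cite{GNY}, and Feehan and Leness \cite{FL-memoir} reduced the conjecture to a gluing hypothesis. We prove the formula for all simply connected $X$ (Theorem \ref{thm:wall}) without describing the moduli space near a reducible connection. The idea is that $X$ differs from a rational surface by a cork twist, so that the difference of their invariants has finite type, and that a jump of finite type across a wall must vanish.

The remaining analysis follows the $u$-plane integral of Moore and Witten \cite{MW}. We use the completed theta functions of Zwegers \cite{Z}, which Korpas and Manschot \cite{KoMa} applied to this integral. The case of period points of square zero is due to G{\"o}ttsche and Zagier \cite{GZ}. Our addition is an estimate for period points of positive square, resting on a convexity property of the blowup functions. The passage from there to symplectic manifolds uses Lefschetz pencils as in \cite{Sivek}.

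Section \ref{sec:background} collects the results that we quote. Section \ref{sec:wall} proves the wall-crossing formula, and Section \ref{sec:structure} proves Theorem \ref{thm:structure}. In Section \ref{sec:lf} we compute the leading coefficient of a Lefschetz fibration, and in Section \ref{sec:proof} we deduce Theorem \ref{thm:main}.

\section{Background on Donaldson invariants}\label{sec:background}

\subsection{Chambers}

We use the normalization of \cite{KM-structure} and identify $H_2$ with $H^2$. We regard $D^w_X$ as a linear function on $\mathbb A(X)=\mathrm{Sym}^*(H_0(X)\oplus H_2(X))$, graded so that $H_2$ has degree $1$ and $x$ has degree $2$. It vanishes outside the degrees $d\equiv d_0=-w^2-3\chi_h\pmod 4$, and $D^{w+2\alpha}_X=(-1)^{\alpha^2}D^w_X$. We write $\sigma$ for the signature.

Suppose that $X$ is simply connected with $b^+=1$, and fix a component $\Omega$ of the positive cone. A class $\xi$ has \emph{type} $(w,d)$ if $\xi\equiv w\pmod 2$ and $-(d+3)\le\xi^2<0$. Its \emph{level} is $(d+3+\xi^2)/4$, and its \emph{wall} is $\xi^\perp\cap\Omega$. The level of a wall is the largest level of a class defining it.

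By \cite{KoM} (see also \cite{G,GZ}), the degree $d$ invariant of a generic metric depends only on the chamber containing its period point $H$, and its jump across a wall depends only on the cooriented wall. We denote this invariant by $D^w_{X,H}$. Every chamber contains a period point, as one sees by stretching the neck around a surface of positive square. If $H$ lies on walls, we let $D^w_{X,H}$ be the average of the invariants at $H\pm\epsilon v$ for generic $v$ and small $\epsilon$.

If $\Sigma\in\overline\Omega$ is an integral class with $\Sigma^2=0$ and $w\cdot\Sigma$ odd, then the horoball $\{H^2=1,\ H\cdot\Sigma<(d+3)^{-1/2}\}$ meets no wall. We write $D^w_{X,\Sigma}$ for the invariant there. It is computed by metrics with a long neck around a surface representing $\Sigma$. In particular it is zero if that surface is a sphere, since the neck then carries no flat connection. When $b^+>1$ these subscripts are to be ignored.

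\subsection{The blowup formula}

Let $\tau$ lie in the upper half plane, with $y=\im\tau$ and $q=e^{2\pi i\tau}$. Let $\theta_j(v)$ be the Jacobi theta functions, so that $\theta_4(v)=\sum(-1)^nq^{n^2/2}e^{2inv}$, and put $\theta_j=\theta_j(0)$. With $E_2=1-24q-\cdots$ the Eisenstein series, set
\[
\varpi=\theta_2\theta_3,\qquad U=\frac{\theta_2^4+\theta_3^4}{\varpi^2},\qquad T=\frac U6-\frac{E_2}{6\varpi^2}.
\]
Then $T\to0$ as $y\to\infty$, and $dU=-\frac{\pi i}2\theta_4^8\varpi^{-2}d\tau$. Put $\tau_D=-1/\tau$, and define $y_D$ and $q_D$ accordingly. The function $U$ is the universal covering of $\cc\setminus\{\pm2\}$, with deck group generated by $\tau\mapsto\tau+4$ and $\tau_D\mapsto\tau_D+1$. We have $U=2+64q_D+\cdots$ and
\begin{equation}\label{eq:dual}
\varpi=-i\tau_D\varpi_D,\qquad T=T_D+\frac1{\pi i\tau_D\varpi_D^2},
\end{equation}
where $\varpi_D=1+O(q_D)$ and $T_D=\frac12+O(q_D)$ are power series in $q_D$.

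Let $\hat X=X\#\cpbar$ have exceptional class $E$. Fintushel and Stern \cite{FS} proved that
\begin{equation}\label{eq:blowup}
D^w_{\hat X}(ze^{sE})=D^w_X(zB(x,s)),\qquad D^{w+E}_{\hat X}(ze^{sE})=D^w_X(zS(x,s))
\end{equation}
for $z\in\mathbb A(X)$. When $b^+=1$ this holds in each degree for period points on $\hat X$ close to the one on $X$; see \cite{GZ}. The series $B=1-s^4/12+xs^6/90+\cdots$ and $S=s+\cdots$ are given by
\begin{equation}\label{eq:BS}
B(U,s)=e^{-Ts^2}\,\frac{\theta_4(s/\varpi)}{\theta_4},\qquad S(U,s)=e^{-Ts^2}\,\frac{\theta_1(s/\varpi)}{\theta_4},
\end{equation}
and as functions of $s$ they satisfy
\begin{equation}\label{eq:toda}
(\log B)''=-S^2/B^2,\qquad(\log S)''=-B^2/S^2.
\end{equation}
Poisson summation turns \eqref{eq:BS} into
\begin{equation}\label{eq:Bdual}
B(U,s)=\frac{e^{-T_Ds^2}}{\theta_2(0|\tau_D)}\sum_{n\text{ odd}}q_D^{n^2/8}e^{-ns/\varpi_D},
\end{equation}
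and the same formula for $S$ with a sign $(-1)^{(n+1)/2}$ in the $n$th term. Write the $n$th term as $e^{-s^2/2-ns}b_n(U-2,s)$. Then $b_n(u,s)\in\cc[s][[u]]$ is divisible by $u^{(n^2-1)/8}$, and $b_{\pm1}(0,s)=\frac12$.

\subsection{Basic classes}

A series $f(\Gamma,p)$, with $\Gamma\in H_2(X;\cc)$, has \emph{finite type} if a power of $\partial_p^2-4$ annihilates it. In that case $f=f^++f^-$, with $f^\pm$ annihilated by a power of $\partial_p\mp2$. For $f=D^w_X(e^{\Gamma+px})$ the grading gives $f^-(\Gamma,p)=i^{-d_0}f^+(i\Gamma,-p)$.

If $b^+>1$, then Mu{\~n}oz \cite[Theorem 6]{M-basic} showed that this $f$ has finite type and that $f^+$ is a finite sum of the form \eqref{eq:T}. We set $\calt^w_X=f^+$ in this case, and \eqref{eq:asymp} is then clear. For $X$ of simple type the usual Donaldson series is $2\calt^w_X(\Gamma,0)$. By \eqref{eq:blowup} and \eqref{eq:Bdual}, the coefficients for $\hat X$ and either $w$ or $w+E$ are
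\begin{equation}\label{eq:Pblowup}
P_{K+nE}(\Gamma+sE,p)=\pm\, b_n(\partial_p,s)P_K(\Gamma,p),\qquad n\text{ odd}.
\end{equation}

\begin{theorem}[Mu{\~n}oz]\label{thm:munoz}
Let $X$ be simply connected or have $b^+>1$. Let $\Sigma\subset X$ be a surface of genus $g\geq1$ with $\Sigma^2=0$ and $w\cdot\Sigma$ odd. Suppose that $f=D^w_{X,\Sigma}(e^{\Gamma+px})$ and the corresponding series for $w+\Sigma$ have finite type. Then
\[ f^+=\sum_{j\text{ even},\ |j|\le2g-2}f_j, \]
where $f_j$ is annihilated by a power of $\partial_\Sigma-\Sigma\cdot\Gamma-j$. Replacing $w$ by $w+\Sigma$ changes each $f_j$ only by a sign. If $g\geq2$, then $f_{2g-2}$ is annihilated by both $\partial_\Sigma-\Sigma\cdot\Gamma-(2g-2)$ and $\partial_p-2$.

The same statements hold if $f$ is the difference of such series for two simply connected manifolds with identified intersection forms, provided only that the differences have finite type.
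\end{theorem}

For $b^+>1$ the decomposition is \cite[Lemma 14]{M-basic}. Its proof uses only the eigenvalues of $\mu(\Sigma)$ on the Fukaya--Floer homology of $S^1\times\Sigma$ modulo $x^2-4$ and $H_1(\Sigma)$, which are computed in \cite[Theorem 5.9]{M-ff}. It therefore applies to any class in that group which is killed by a power of $x^2-4$. In the simply connected cases, finite type and the nondegeneracy of the pairing show that the relative invariant, or the difference of the two, is such a class. The assertion about $f_{2g-2}$ holds because the extremal summands have rank one \cite{M-ring}.

\section{Corks and wall-crossing}\label{sec:wall}

All closed manifolds in this section are simply connected with $b^+=1$. For $\xi\equiv w\pmod2$ define $\delta_\xi:\mathbb A(X)\to\cc$ by
\begin{equation}\label{eq:delta}
\delta_\xi(e^{\Gamma+px})=8\,i^{-w^2-1}(-1)^{(\frac{\xi-w}2)^2}\left[\frac{\theta_4^{\sigma+8}}{\varpi^3}\,q^{-\xi^2/8}\,e^{pU+T\Gamma^2+i\xi\cdot\Gamma/\varpi}\right]_{q^0},
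\end{equation}
where the brackets denote the constant term in $q$.

\begin{theorem}\label{thm:wall}
For $H,H'\in\Omega$ not lying on walls,
\[ D^w_{X,H}-D^w_{X,H'}=\sum_{\xi\cdot H'<0<\xi\cdot H}\delta_\xi. \]
\end{theorem}

For a toric surface, a wall meeting the ample cone, and elements of $\mathrm{Sym}^*H_2$, this is \cite[Theorem 4.2]{GNY} combined with the comparison theorems of Li \cite{Li} and Morgan \cite{Morgan}. We have converted from the complex orientation, and we choose the homology orientation attached to $\Omega$ so that the overall sign is as stated.

Fix two manifolds $X,X'$ and an isometry of their intersection forms which preserves $\Omega$. Extend it to all blowups, and set $\Delta^w_H=D^w_{X,H}-D^w_{X',H}$.

\begin{proposition}\label{prop:cork}
There is an integer $m$ such that $\Delta^w_H((x^2-4)^mz)=0$ for all $w$, $H$ and $z$, on every blowup.
\end{proposition}

\begin{proof}
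The isometry is induced by an $h$-cobordism \cite{Wall,Kreck}. By the cork theorem \cite{CFHS,Matveyev} we can therefore write $X=X_1\cup_YC$ and $X'=X_1\cup_YC'$, with $C$ and $C'$ contractible and with the isometry induced by the identity of $X_1$. We perform all blowups inside $X_1$, so that the homology sphere $Y$ never changes. By \eqref{eq:blowup} we may assume that $w$ is odd on an exceptional sphere, and then $X_1$ has no flat connections.

We use Floer's complex of $Y$ over $\qq$ and its interaction with the trivial connection, as in \cite{Froyshov} and \cite[Chapter 7]{D-book}. Since $Y$ bounds a contractible manifold with either orientation, the two classes which count trajectories to and from the trivial connection are exact. Thus the Floer cohomology of $Y$ equals its reduced version. The point class acts on it by an operator $u$, and in our normalization Fr{\o}yshov's nilpotency theorem says that $(u^2-4)^m=0$ for some $m$.

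Give $X_1$ a generic metric with a cylindrical end and period point close to $H$. There are no reducible instantons in the relevant range of energies. Counting instantons cut down by $z$ gives a Floer cocycle $c(z)$ from those with irreducible limits, and a number $n(z)$ from those with trivial limit. Sliding a point down the end shows that $c(xz)$ represents $u[c(z)]$. Indeed, the only correction comes from breaking at the trivial connection, and it is a multiple of one of the two exact classes above.

Now stretch the neck of $X$ along $Y$. A limit of the zero-dimensional cut-down moduli space either has an irreducible flat connection on the neck or is trivial on $C$. An irreducible instanton on $C$ with trivial limit would contribute three gluing parameters, and any further breaking or bubbling also costs a positive dimension. The trivial connection on $C$ is regular, so
\[ D^w_{X,H}(z)=\langle c(z),c_C\rangle+n(z), \]
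where the chain $c_C$ counts the isolated instantons on $C$. Its boundary counts trajectories to the trivial connection and so does not depend on $C$. Hence $c_C-c_{C'}$ is a cycle, and $\Delta^w_H(z)=\langle[c(z)],[c_C-c_{C'}]\rangle$. The proposition follows.
\end{proof}

The next lemma needs only Uhlenbeck compactness. When every $\xi\cdot\Sigma_i$ vanishes, it is a form of the familiar divisibility of wall-crossing terms by powers of $\xi$.

\begin{lemma}\label{lem:support}
Suppose that $w$ is odd on some sphere, that $\pm\xi$ are the only classes of type $(w,d)$ defining the wall $W$, and that they have level $l$. Let $\Sigma_0,\dots,\Sigma_l\subset X$ be disjoint spheres with $|\xi\cdot\Sigma_i|\le1$. Put $\rho_i=\Sigma_i$ if $\xi\cdot\Sigma_i=0$, and $\rho_i=\Sigma_i^2+x$ otherwise, the square being taken in $\mathbb A(X)$. Then $D^w_X$ does not jump across $W$ on any degree $d$ multiple of $\rho_0\cdots\rho_l$.
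\end{lemma}

\begin{proof}
A connection defines a holomorphic bundle on $\Sigma_i$, which we twist to have degree $-2$ in the first case and $-1$ in the second. Let $V_i$ be the locus where its $\bar\partial$-operator is not surjective. The index is $0$ or $1$, so $V_i$ has real codimension $2$ or $4$. By the Porteous and index formulas it is dual to $\mu(\Sigma_i)$ or $\frac12\mu(\Sigma_i^2+x)$ respectively.

The reducible connection determined by $\xi$ restricts to $\mathcal O(-1)\oplus\mathcal O(-1)$ or $\mathcal O\oplus\mathcal O(-1)$, so a neighborhood of it misses $V_i$. As in \cite[Chapters 5 and 9]{DK}, we make $V_i$ transverse to the moduli spaces by a perturbation depending on the connection over a tubular neighborhood $\nu_i$ of $\Sigma_i$. We take the $\nu_i$ disjoint and the perturbation zero near the reducible.

Take a short generic path of metrics which crosses $W$. Cut down the parametrized moduli space by the $V_i$, and by the usual representatives for the remaining factors, to obtain a $1$-manifold. A bubble lowers the dimension by $8$ and removes conditions of codimension at most $6$, so no sequence in this $1$-manifold can bubble and converge to an irreducible connection. There are no flat connections. A sequence converging to the reducible has at most $l$ bubble points, so it converges on some $\nu_i$ and eventually leaves $V_i$. Thus the $1$-manifold is compact, and the jump is zero.
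\end{proof}

By a \emph{system of jumps} on $X$ we mean a linear function $J_W$ in degree $d$ for each cooriented wall $W$ of each type $(w,d)$ on each blowup of $X$, subject to
\begin{equation}\label{eq:system}
J^w_W(z)=\sum_{W'}J^w_{W'}(z)=\sum_{W'}J^{w+E}_{W'}(zE).
\end{equation}
Here $W'$ runs over the walls in one further blowup which restrict to $W$. The jumps of $D_X$ and of $\Delta$ form such systems, by \eqref{eq:blowup}.

\begin{lemma}\label{lem:minimal}
Given a nonzero system of jumps, there are a blowup $X_0$ of $X$, a class $\xi$ of type $(w,d)$ and level $l$ on $X_0$, and an element $z$ of degree $d$, with the following property. For all $M'\geq M\geq0$, we can choose the signs of the exceptional classes of $X_0\#M'\cpbar$ so that the jump for $w+E_1+\dots+E_M$ across the wall of $\xi_M=\xi+E_1+\dots+E_M$ is nonzero on $zE_1\cdots E_M$. The same holds for systems defined only on $\mathrm{Sym}^*H_2$.
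\end{lemma}

\begin{proof}
Among the walls with nonzero jump, choose one of least level $l$, defined by a class $\xi$ of that level. The walls in \eqref{eq:system} are defined by classes $\xi'+nE$, with $\xi'$ defining the same wall as $\xi$. All have level less than $l$, except the wall of $\xi$ in the first sum and those of $\xi\pm E$ in the second. So the first of these, and at least one of the other two, is a wall of level $l$ with nonzero jump on $z$ or $zE$ respectively. Now repeat.
\end{proof}

\begin{proposition}\label{prop:independent}
The difference $\Delta^w_H$ does not depend on $H$.
\end{proposition}

\begin{proof}
Otherwise apply Lemma \ref{lem:minimal} to its jumps, and let $J$ be the jump across the wall of $\xi_{2M}$, so that $J(zE_1\cdots E_{2M})\neq0$. In degree $d+2M$ this class has level $l$, and for large $M$ it is the only class up to sign which defines its wall. Group the exceptional classes in pairs $E,E'$ and write
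\[ EE'=-x+(E^2+x)-E(E-E'). \]
Here $E$ and $E-E'$ are represented by spheres on which $\xi_{2M}$ takes the values $-1$ and $0$. Expand the product over the $M$ pairs. By Lemma \ref{lem:support}, applied to both manifolds, $J$ kills each term in which more than $l$ pairs contribute something other than $-x$. Therefore $J(z'x^j)\ne0$ for some $j$ and some $z'$ of degree at most $d+2l$.

By Proposition \ref{prop:cork} we may take $j<2m$. The degree of $z'x^j$ is now bounded independently of $M$, whereas $\xi_{2M}^2\to-\infty$. For large $M$ the hyperplane $\xi_{2M}^\perp$ is thus not a wall in that degree, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\xi,\xi'\in L=\langle1\rangle\oplus b\langle-1\rangle$ be primitive vectors with the same odd negative square, each orthogonal to a sublattice $3\langle-1\rangle$. Then some isometry of $L$ takes $\xi'$ to $\xi$.
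\end{lemma}

\begin{proof}
The vectors are equivalent over $\qq$, and over $\zz_p$ for odd $p$, by Witt's theorem. Over $\zz_2$ their orthogonal complements are odd unimodular lattices on isometric spaces, and so are isometric \cite[93:16]{OM}. The space $\xi^\perp$ is indefinite of rank at least $3$. At each prime, the isometries of $3\langle-1\rangle$ include a reflection and rotations of every unit spinor norm. Strong approximation \cite[104:4]{OM} for $\xi^\perp$ therefore promotes the local equivalences to a global one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
Summing \eqref{eq:delta} over the classes $\xi+nE$ and using \eqref{eq:BS} gives
\[
\sum_{n\text{ even}}\delta_{\xi+nE}(ze^{sE})=\delta_\xi(zB),\qquad
\sum_{n\text{ odd}}\delta_{\xi+nE}(ze^{sE})=\delta_\xi(zS).
\]
So the actual jumps minus the predicted ones form a system of jumps. Comparing coefficients of $s^6$ lets us trade $x$ for $E^6/8$ in both, and it suffices to show that the system vanishes on $\mathrm{Sym}^*H_2$.

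If it does not, Lemma \ref{lem:minimal} gives a nonzero jump at the wall of a primitive class $\xi$ which is orthogonal to three exceptional classes and has $\xi^2=-(2a+1)$ for some $a\geq1$. By Proposition \ref{prop:independent} the actual jumps are preserved by isometries, and so evidently are the predicted ones. By Lemma \ref{lem:lattice} we may thus assume that the manifold is a toric blowup of $\mathbb{CP}^2$ and that $\pm\xi=a\ell-(a+1)E_1$, where $\ell$ is the class of a line. The wall of $\xi$ then contains ample classes close to $(a+1)\ell-aE_1$. This contradicts the toric case of the theorem.
\end{proof}

\section{Basic classes when $b^+=1$}\label{sec:structure}

Let $X$ be simply connected with $b^+=1$. Its intersection form is either odd or, by \cite{D-spin}, hyperbolic. So we can identify it with the form of $R=\mathbb{CP}^2\#b\cpbar$ or $R=S^2\times S^2$. Let $\ell\in\overline\Omega$ be the class of a line or a ruling respectively. We use the same $\ell$ on all blowups. By Propositions \ref{prop:cork} and \ref{prop:independent},
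\[ \Delta(\Gamma,p)=(D^w_{X,H}-D^w_{R,H})(e^{\Gamma+px}) \]
has finite type and does not depend on $H$.

Say that $(X,w)$ is \emph{prepared} if $R=\mathbb{CP}^2\#b\cpbar$ and $w\cdot G$ is odd, where $G$ is the class of a line minus one of the exceptional classes. In that case $D^w_{R,G}=0$. Any pair becomes prepared after we blow up three times and add the last exceptional class $E$ to $w$. We recover the original invariants by differentiating once in the direction $E$ and restricting to $H_2(X)$.

\begin{lemma}\label{lem:Delta}
The series $\Delta^+$ is a finite sum of the form \eqref{eq:T}, and its coefficients satisfy \eqref{eq:Pblowup}.
\end{lemma}

\begin{proof}
We may assume that $(X,w)$ is prepared. The classes $v^2G-2(v\cdot G)v$ with $v^2$ odd have square zero, pair oddly with $w$, and span $H_2(X;\qq)$. By Theorem \ref{thm:munoz}, the series $e^{-\Gamma^2/2}\Delta^+$ satisfies an ordinary differential equation with constant coefficients and real characteristic roots in each of these directions. This gives the stated form, and \eqref{eq:Pblowup} follows from \eqref{eq:blowup}.
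\end{proof}

For characteristic $K$ define
\begin{equation}\label{eq:rK}
r_K=4\varepsilon(-1)^{\frac{w^2+K\cdot w}2}\Res_{q_D=0}\left(\frac{\theta_2(0|\tau_D)^\sigma}{\varpi_D}\,q_D^{-K^2/8}\,e^{pU+T_D\Gamma^2+K\cdot\Gamma/\varpi_D}\,dU\right),
\end{equation}
where $\varepsilon$ is the universal sign in \eqref{eq:PsiD} below. The pole has order at most $(K^2-\sigma)/8$, which is an integer. So $r_K$ is a polynomial times $e^{\Gamma^2/2+2p+K\cdot\Gamma}$, and it vanishes unless $K^2\geq\sigma+8$. We set
\begin{equation}\label{eq:defT}
\calt^w_X=\Delta^++\sum_{K\cdot\ell<0}r_K.
\end{equation}
By \eqref{eq:Bdual} and Lemma \ref{lem:Delta}, the coefficients of $\calt^w_X$ satisfy \eqref{eq:Pblowup}.

If $K=(a,a_1,\dots,a_b)$ is characteristic on $\mathbb{CP}^2\#b\cpbar$ and $K^2\geq\sigma+8$, then $|a|>|a_i|$ for all $i$. Thus for a prepared pair, $r_K\neq0$ implies that $K\cdot G$ is nonzero and has the same sign as $K\cdot\ell$. Moreover, for $h\in\Omega$, projecting onto the span of $h$ and $G$ gives
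\[ K^2\le\frac{2(K\cdot h)(K\cdot G)}{h\cdot G}-\frac{h^2(K\cdot G)^2}{(h\cdot G)^2}, \]
and the complement of that span is negative definite. It follows that for each $A$, only finitely many terms of \eqref{eq:defT} have $K\cdot h>-A$. By \eqref{eq:Pblowup} this finiteness holds for unprepared pairs too.

\subsection{The completed theta function}

Assume that $(X,w)$ is prepared. For $\zeta\in H_2(X;\cc)$ put $a=\re\zeta/\pi y$, so that
\begin{equation}\label{eq:modulus}
|q^{-\xi^2/8}e^{\xi\cdot\zeta}|=e^{\pi y((\xi/2+a)^2-a^2)}.
\end{equation}
Define
\[
\rho_H(\xi;\tau,\zeta)=\begin{cases}\erf\big(\sqrt{2\pi y/H^2}\ H\cdot(\xi/2+a)\big)&\text{if }H^2>0,\\ \sgn\big(H\cdot(\xi/2+a)\big)&\text{if }H^2=0.\end{cases}
\]
Let $H\in\overline\Omega$ either have positive square or be primitive with $H^2=0$ and $w\cdot H$ odd. Set
\[
\Psi=2i^{-w^2-1}\frac{\theta_4^\sigma}{\varpi}e^{pU+T\Gamma^2}\sum_{\xi\equiv w}(-1)^{(\frac{\xi-w}2)^2}(\rho_H-\rho_G)\Big(\xi;\tau,\frac{i\Gamma}\varpi\Big)\,q^{-\xi^2/8}e^{i\xi\cdot\Gamma/\varpi}.
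\]
The sum is an indefinite theta function in the sense of \cite[Chapter 2]{Z}. Since $\xi\cdot G$ is always odd, it is smooth on any given compact set of values of $\tau$ once $\Gamma$ is small. Apply the transformation law under $\tau\mapsto-1/\tau$ \cite[Proposition 2.7]{Z}. The powers of $\tau_D$ cancel, and the Gaussian factor cancels against the last term of \eqref{eq:dual}. We get
\begin{multline}\label{eq:PsiD}
\Psi=2\varepsilon\,\frac{\theta_2(0|\tau_D)^\sigma}{\varpi_D}\,e^{pU+T_D\Gamma^2}\\
\times\sum_{K}(-1)^{\frac{w^2+K\cdot w}2}(\rho_H-\rho_G)\Big(K;\tau_D,\frac{\Gamma}{\varpi_D}\Big)\,q_D^{-K^2/8}e^{K\cdot\Gamma/\varpi_D},
\end{multline}
summed over characteristic $K$, for a universal sign $\varepsilon$. This holds on the dense open set where no argument of a sign function vanishes.

The first expression for $\Psi$ is invariant under $\tau\mapsto\tau+4$, as we see on replacing $\xi$ by $-\xi$. The second is invariant under $\tau_D\mapsto\tau_D+1$. So for small $\Gamma$, we may view $\Psi$ as a function of $U$ on any given compact subset of $\cc\setminus\{\pm2\}$. The substitution $\tau\mapsto\tau+2$ gives
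\begin{equation}\label{eq:rotate}
\Psi(-U;i\Gamma,-p)=i^{-w^2-1}\Psi(U;\Gamma,p).
\end{equation}

Fix a circle $\gamma_\infty$ around $U=\infty$ on which $y$ is constant and $|T|\le\frac14$. Let $\gamma_+$ be the circle $y_D=Y$ around $U=2$, and let $\gamma_-$ be its image under $U\mapsto-U$. Orient all three counterclockwise. Let $N_\infty$ be defined like $\Psi$, with $\rho_H-\sgn(\xi\cdot H)$ in place of $\rho_H-\rho_G$. Since $\delta_{-\xi}=-\delta_\xi$ and $D^w_{R,G}=0$, Theorem \ref{thm:wall} says that for small $\Gamma$,
\begin{equation}\label{eq:contour}
D^w_{R,H}(e^{\Gamma+px})=\frac1{2\pi i}\oint_{\gamma_\infty}(\Psi-N_\infty)\,dU.
\end{equation}

For $H^2=0$ the evaluation of this integral is essentially that of \cite{GZ}.

\begin{proposition}\label{prop:boundary}
Let $\Sigma\in\overline\Omega$ be primitive with $\Sigma^2=0$ and $w\cdot\Sigma$ odd. Then $f=D^w_{X,\Sigma}(e^{\Gamma+px})$ has finite type. For $j>0$, its component $f_j$ is the sum of the terms of $\calt^w_X$ with $K\cdot\Sigma=j$.
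\end{proposition}

\begin{proof}
By \eqref{eq:blowup} and \eqref{eq:Pblowup} we may assume that $(X,w)$ is prepared. Take $H=\Sigma$. Then $N_\infty=0$ and $\Psi$ is holomorphic, so we can replace $\gamma_\infty$ by $\gamma_+\cup\gamma_-$. Work on an open set of small $\Gamma$ for which $\Gamma\cdot\Sigma$ and $\Gamma\cdot G$ have argument near $\pi/4$. Since $K\cdot\Sigma$ and $K\cdot G$ are even, \eqref{eq:PsiD} shows that $\gamma_+$ contributes
\[ \sum_{K\cdot G<0\le K\cdot\Sigma}r_K-\sum_{K\cdot\Sigma<0\le K\cdot G}r_K. \]
These classes have $K^2\le0$, so the poles in \eqref{eq:rK} have bounded order. Hence each $r_K$ above is killed by fixed powers of $\partial_p-2$ and $\partial_\Sigma-\Sigma\cdot\Gamma-K\cdot\Sigma$. By \eqref{eq:rotate}, the contribution of $\gamma_-$ is killed by a power of $\partial_p+2$. Adding $\Delta$ and comparing with \eqref{eq:defT} proves the proposition.
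\end{proof}

\subsection{Period points of positive square}

When $H^2>0$ the function $\Psi$ is not holomorphic, and two estimates are needed.

\begin{lemma}\label{lem:Phi}
Put $\Phi(\tau,t)=\re(Tt^2)-(\im(t/\varpi))^2/\pi y$. Then $\Phi(\tau,t)<|t|^2/2$ for all $\tau$ and all $t\neq0$.
\end{lemma}

\begin{proof}
Fix $\tau$ and let $\psi=\frac12\log(|B|^2+|S|^2)$. This is a smooth function of $t$, because $\theta_1$ and $\theta_4$ have no common zero. By \eqref{eq:BS}, the sum $\psi+\Phi$ is doubly periodic. For a unit direction $v$, the convexity of $(\alpha,\beta)\mapsto\log(e^{\alpha}+e^{\beta})$ gives
\[
\partial_v^2\psi\geq\frac{|B|^2\,\partial_v^2\log|B|+|S|^2\,\partial_v^2\log|S|}{|B|^2+|S|^2}.
\]
By \eqref{eq:toda} we have $\partial_v^2\log|B|=-\re(v^2S^2/B^2)\geq-|S|^2/|B|^2$, and similarly for $S$. So $\partial_v^2\psi\geq-1$, with strict inequality almost everywhere since $S/B$ is not constant. The average of $\partial_v^2(\psi+\Phi)$ over a period parallelogram is zero, and $\partial_v^2\Phi=2\Phi(\tau,v)$. Hence $2\Phi(\tau,v)<1$.
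\end{proof}

\begin{lemma}\label{lem:tail}
Let $h\in\Omega$ and $A\geq0$. Let $\zeta=uh+\zeta'$, where $\zeta'$ is bounded and orthogonal to $h$. Then uniformly in $u\in\cc$ and in $y$ bounded away from zero,
\[
\sum_\xi\big|\rho_h(\xi;\tau,\zeta)-\sgn(\xi\cdot h+A)\big|\,\big|q^{-\xi^2/8}e^{\xi\cdot\zeta}\big|=O\big(e^{\pi yA^2/4h^2-A\re u}\big).
\]
\end{lemma}

\begin{proof}
Let $k$ and $\alpha$ be the components of $\xi/2$ and $a$ along $h/\sqrt{h^2}$, and let $c=A/(2\sqrt{h^2})$. In \eqref{eq:modulus}, the directions orthogonal to $h$ contribute a decaying Gaussian times a bounded factor. The direction of $h$ contributes $e^{\pi y(k^2+2k\alpha)}$.

If $k+\alpha$ and $k+c$ have the same sign, we use $|\erf(v)-\sgn(v)|\le e^{-v^2}$. The first factor of the summand times $e^{\pi y(k^2+2k\alpha)}$ is then at most $e^{-\pi y((k+\alpha)^2+\alpha^2)}$, and $-\alpha^2\le c^2-2c\alpha$. Otherwise $(k+\alpha)(k+c)\le0$, which implies
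\[ k^2+2k\alpha\le-(k+c)^2+c^2-2c\alpha. \]
In both cases we obtain $e^{\pi y(c^2-2c\alpha)}$, which is the stated bound, times a Gaussian whose sum over the lattice is uniformly bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Uniqueness follows by taking $h$ generic and letting $t\to+\infty$. We prove \eqref{eq:asymp} for the sum \eqref{eq:defT}. It is enough to treat prepared pairs, if we allow $\Gamma=th+\Gamma'$ with $\Gamma'$ bounded and orthogonal to $h$, since we can then differentiate in $\Gamma'$ by Cauchy's formula. Choose $A$ so that $K\cdot h\ne-A$ for all characteristic $K$. Take it so large that $K\cdot h>-A$ whenever $r_K\neq0$ and $K\cdot G>0$; this is possible by the finiteness established after \eqref{eq:defT}, applied to $-K$.

Take $H=h$. Let $N_+$ be given by \eqref{eq:PsiD} with $\rho_h-\sgn(K\cdot h+A)$ in place of $\rho_h-\rho_G$. For small $\Gamma$ with $\arg(\Gamma\cdot G)$ near $\pi/4$, termwise integration gives
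\[ I_+:=\frac1{2\pi i}\oint_{\gamma_+}(\Psi-N_+)\,dU=\sum_{K\cdot\ell<0,\ K\cdot h>-A}r_K. \]
Define $N_-$ and $I_-$ from these by the symmetry \eqref{eq:rotate}. If $\mathcal R$ is the region between the three circles, then \eqref{eq:contour} and Stokes' theorem give
\begin{multline}\label{eq:stokes}
D^w_{R,h}(e^{\Gamma+px})=I_++I_-\\+\frac1{2\pi i}\left(\oint_{\gamma_+}N_+\,dU+\oint_{\gamma_-}N_-\,dU-\oint_{\gamma_\infty}N_\infty\,dU+\int_{\mathcal R}\bar\partial\Psi\wedge dU\right).
\end{multline}
The right side no longer involves $\rho_G$. Its series have Gaussian decay, so it is defined and real analytic for all $\Gamma$. It agrees with a holomorphic function on an open set, hence is entire. Thus \eqref{eq:stokes} holds for all $\Gamma$ and all large $Y$.

Now let $t$ be large with $|\arg t|\le\pi/4$, and choose $Y=(\log|t|)/\pi$. Below, $N$ denotes a constant independent of $t$. On $\gamma_+$ we have $|q_D|=|t|^{-2}$, so $T_Dt^2=t^2/2+O(1)$ and $t/\varpi_D=t+O(1)$. Lemma \ref{lem:tail} gives
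\[ N_+=O\big(|t|^Ne^{|t|^2h^2/2-A\re t}\big), \]
which is within the error of \eqref{eq:asymp} because $\re t\geq|t|/\sqrt2$. Since $\re(-t^2)\le0$, the terms $N_-$, $I_-$ and $\Delta^-$ are all $O(e^{N|t|})$. Lemma \ref{lem:tail} with $A=0$ gives $N_\infty=O(e^{|t|^2h^2/4})$.

It remains to bound $\bar\partial\Psi$. Only $\rho_h$ contributes, and in the notation of Lemma \ref{lem:tail} its derivative carries the factor $e^{-2\pi y(k+\alpha)^2}$. By \eqref{eq:modulus}, on a compact set of values of $\tau$ we get $\bar\partial\Psi=O(|t|^Ne^{h^2\Phi})$, and there Lemma \ref{lem:Phi} gives $\Phi\le(\frac12-\epsilon)|t|^2$ for some $\epsilon>0$. Near $U=2$ we use \eqref{eq:PsiD}. For $y_D\le Y$ it gives the same bound with $\Phi$ replaced by
\[ \re(T_Dt^2)-\frac{(\re(t/\varpi_D))^2}{\pi y_D}. \]
Once $y_D$ exceeds a fixed constant, this is at most $(\frac12-\frac1{4y_D})|t|^2$ for every complex $t$. By \eqref{eq:rotate} the same estimate applies near $U=-2$. The integral over $\mathcal R$ is therefore
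\[ O\big(|t|^N\exp(|t|^2h^2(\tfrac12-\tfrac1{4Y}))\big), \]
which is negligible because $Y$ grows only logarithmically. What is left of $D^w_{X,h}$ is $\Delta^++I_+$, and this is the sum in \eqref{eq:asymp}.
\end{proof}

\section{Donaldson invariants of Lefschetz fibrations}\label{sec:lf}

Let $Z\to S^2$ be a relatively minimal Lefschetz fibration with fiber $F$ of genus $g\geq2$, and let $w\cdot F$ be odd. The generalized $(2g-2)$-eigenspace of $\mu(F)$ on the Floer homology of $S^1\times F$ is one-dimensional, and $x$ acts on it by $2$ \cite{M-ring}, \cite[Section 7]{KM-excision}. So $e^{(2g-2)s}$ occurs in $D^w_{Z,F}(e^{sF})$ with a constant coefficient $c(Z)$. This coefficient is nonzero by \cite[Proposition 8.2]{Sivek}, which says that the relative invariant of a relatively minimal fibration over the disk has a nonzero component in that eigenspace.

\begin{proposition}\label{prop:fiber}
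Suppose that $Z$ has $b^+>1$, or that it is simply connected with $b^+=1$ and $F\in\overline\Omega$. Let $F$ be primitive. Then every basic class has $K\cdot F\le2g-2$. Those with equality satisfy $\partial_pP_K=\partial_FP_K=0$, and the sum of their values $P_K(0,0)$ is $c(Z)\neq0$.
\end{proposition}

\begin{proof}
For $j>0$, the terms of $\calt^w_Z$ with $K\cdot F=j$ add up to $f_j$. This is clear if $b^+>1$, and it is Proposition \ref{prop:boundary} if $b^+=1$. Now apply Theorem \ref{thm:munoz}.
\end{proof}

\begin{proposition}\label{prop:constant}
If $g\geq6$, all fibers of $Z$ are irreducible, and $w$ is dual to a section, then $|c(Z)|=2^{1+K_Z^2-\chi_h(Z)}$.
\end{proposition}

\begin{proof}
Let $\kappa(Z)>0$ be the ratio of the two sides. Since the eigenspace above is one-dimensional, $c$ is multiplicative under fiber sums up to a factor depending only on $g$. By \cite[Theorem 9]{M-gluing} the relation is
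\[ c(Z\#_FZ')=\pm2^{7g-8}c(Z)c(Z'). \]
The values of $K^2$ and $\chi_h$ on a fiber sum exceed the sums of their values on the summands by $8(g-1)$ and $g-1$. So $\kappa$ is multiplicative.

Let $v(Z)$ be the vector consisting of the number of singular fibers, the signature, and the square of the section. It is additive under fiber sums. Auroux \cite[Theorem 1.1]{Auroux} showed that two such fibrations with the same $v$ become isomorphic, together with their sections, after summing with enough copies of a fixed fibration. Hence $\kappa$ depends only on $v$, and it suffices to check that $\kappa=1$ on three examples with linearly independent $v$.

Take generic genus $g$ pencils on a K3 surface and on an abelian surface, both of Picard rank one, and blow up their base points. For the third example take the elliptic surface $E(g+1)$, viewed as the double of the hyperelliptic fibration with $8g+4$ singular fibers. The vectors are
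\[ (6g+18,-2g-14,-1),\quad(6g-6,2-2g,-1),\quad(16g+8,-8g-8,-2), \]
and they are independent. The Donaldson series of $E(n)$ is $e^{\Gamma^2/2}\sinh^{n-2}(F_0\cdot\Gamma)$, where $F_0$ is the elliptic fiber \cite{KM-structure}, and that of $T^4$ is $4e^{\Gamma^2/2}$ \cite{M-ff}. With \eqref{eq:Pblowup} we get $|c|=2^{1-2g}$, $2^{3-2g}$ and $2^{-g}$ respectively. Thus $\kappa=1$ in each case.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

If $b^+=1$, we choose $\Omega$ to contain $h$. Let $\mathcal N$ be an open neighborhood of $h$ consisting of classes of symplectic forms with canonical class $K_X$. Let $h'\in\mathcal N$ be rational. For arbitrarily large $k$, with $kh'$ an even integral class, there is a Lefschetz pencil in the class $kh'$ \cite{D-pencils} whose fibers are all irreducible \cite[Section 3]{Smith}. Blowing up its $M=(kh')^2$ base points gives a fibration $Z\to S^2$ with
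\[ F=kh'-\sum E_i,\qquad K_Z=K_X+\sum E_i,\qquad 2g-2=kK_X\cdot h'+M. \]
On $Z$ we use the class $w+E_1$, which is odd on $F$.

We first prove the inequality, by the argument of \cite{D-submanifolds}. If $K$ is a basic class of $X$, then $K+\sum E_i$ is a basic class of $Z$ by \eqref{eq:Pblowup}. Proposition \ref{prop:fiber} gives $K\cdot h'\le K_X\cdot h'$, and by continuity this holds throughout $\mathcal N$. A nonzero linear function which is nonnegative on an open set is positive there. So $K\cdot h<K_X\cdot h$ unless $K=K_X$.

Next we show that $K_X$ is basic. By Proposition \ref{prop:fiber}, some basic class $\tilde K$ of $Z$ has $\tilde K\cdot F=2g-2$. As in \cite[Proposition 3.2]{Sivek}, we apply the inequality just proved to $Z$ itself. Whenever $\eta\cdot F>0$, the class $F+\epsilon\eta$ is symplectic for small $\epsilon>0$, with canonical class $K_Z$ \cite[Section 10.2]{GS}. Thus $(K_Z-\tilde K)\cdot\eta\geq0$ for all such $\eta$, which forces
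\[ \tilde K=K_Z-aF=K_X-akh'+(1+a)\sum E_i \]
for some $a\geq0$. By \eqref{eq:Pblowup}, the number $a$ is an even integer.

Suppose that $a>0$. If $b^+>1$, then $K_X-akh'$ is one of the finitely many basic classes of $X$, which is impossible for large $k$. If $b^+=1$, the same reasoning shows that $\tilde K$ does not occur in $\Delta^+$. Also $r_{\tilde K}=0$, because
\[ \tilde K^2=K_Z^2-2a(2g-2)<K_Z^2=\sigma(Z)+8. \]
This contradicts \eqref{eq:defT}. So for large $k$, the class $K_Z$ is the unique basic class with value $2g-2$ on $F$, and $K_X$ is basic by \eqref{eq:Pblowup}.

We now compute $P_{K_X}$. By \eqref{eq:Pblowup} it has the same degree in $p$ as $P_{K_Z}$, namely zero, and then $P_{K_Z}=\pm2^{-M}P_{K_X}$. Proposition \ref{prop:fiber} shows that $\partial_{h'}P_{K_X}=0$. The classes $h'$ span $H_2(X;\rr)$, so $P_{K_X}$ is a constant $c^w$. When $w=0$ the class $w+E_1$ is dual to a section, and Proposition \ref{prop:constant} gives
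\[ |c^0|=2^M|c(Z)|=2^{1+K_X^2-\chi_h}. \]

For general $w$, add a large even multiple of an integral symplectic class to $w$. This gives a class $\alpha\equiv w\pmod2$ with $\alpha^2>0$ and $j=K_X\cdot\alpha+\alpha^2>0$, lying in $\Omega$ if $b^+=1$. Blow up $X$ at $\alpha^2$ points and put $\Sigma=\alpha-\sum E_i$. The class $K_X+\sum E_i$ has value $j$ on $\Sigma$. Its coefficients for the bundles $E_1$ and $E_1+\Sigma$ are $\pm2^{-\alpha^2}c^0$ and $\pm2^{-\alpha^2}c^w$. They agree up to sign by Theorem \ref{thm:munoz} and Proposition \ref{prop:boundary}, so $|c^w|=|c^0|$.

Finally we extract the coefficients of $f(t)=D^w_{X,h}(e^{th})$. Put $r=\sqrt{n/h^2}$ and $\lambda=K_X\cdot h$. Since $f(it)=i^{d_0}f(t)$, for $n\equiv d_0\pmod4$ we have
\[ \frac{D^w_{X,h}(h^n)}{n!}=\frac{2}{\pi r^n}\int_{-\pi/4}^{\pi/4}f(re^{i\phi})\,e^{-in\phi}\,d\phi. \]
Insert \eqref{eq:asymp} with $A>2|\lambda|$. The canonical class contributes an integrand
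\[ c^w\exp\big(\tfrac n2e^{2i\phi}+\lambda re^{i\phi}-in\phi\big). \]
Near $\phi=0$ its exponent is $\frac n2+\lambda r-n\phi^2+i\lambda r\phi+\cdots$. By Laplace's method its integral is asymptotic to $c^w\sqrt{\pi/n}\,e^{n/2+\lambda r-\lambda^2/4h^2}$. The finitely many other terms have $K\cdot h<\lambda$, so they and the error term are smaller by a factor $O(e^{-\epsilon r})$ for some $\epsilon>0$. Stirling's formula now gives
\[ D^w_{X,h}(h^n)\sim2^{3/2}c^w\left(\frac{nh^2}e\right)^{n/2}e^{\lambda r-\lambda^2/4h^2}, \]
which is the formula of Theorem \ref{thm:main}.

If $b^+=1$ and $h$ lies on walls, then passing to an adjacent chamber changes the invariant by at most $\sum_{\xi\cdot h=0}|\delta_\xi(h^n)|$. Evaluate \eqref{eq:delta} along $\gamma_\infty$, where $|T|\le\frac14$. Since $h^\perp$ is negative definite, Cauchy's estimate bounds this sum by $O(n!\,r^{-n}e^{n/4})$, which is negligible. This completes the proof. \qed

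\end{document}
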